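\documentclass[a4paper,12pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}

\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rema}[prop]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Pic}{\mathrm{Pic}}

\title{Del Pezzo fibrations and the integral Hodge conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine by how much the integral Hodge conjecture for cycles of codimension two can fail on a complex fourfold fibred over a surface in del Pezzo surfaces, with a rational section. For fibres of degree at least $5$, $4$, $3$, $2$, $1$, the group of integral Hodge classes modulo algebraic classes is killed by $1$, $2$, $6$, $12$, $60$ respectively. These bounds are optimal, already for unirational fibrations over the plane. In particular, the conjecture fails for cubic surface bundles over $\PP^2$.
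\end{abstract}

\section{Introduction}

Let $X$ be a smooth projective complex variety, and let $Z^4(X)$ be the quotient of the group of Hodge classes in $H^4(X,\Z)$ by the subgroup of classes of algebraic cycles. One says that the {\it integral Hodge conjecture} holds for codimension two cycles on $X$ if $Z^4(X)=0$. Voisin established this property for uniruled threefolds \cite{V1}, and for fibrations in cubic threefolds over a curve with mildly singular fibres \cite{V2}. Colliot-Th\'el\`ene and Voisin \cite{CTV} related $Z^4(X)$ to unramified cohomology in degree $3$, and deduced that $Z^4(X)=0$ for every fibration in quadrics over a surface \cite[Corollaire 8.2]{CTV}.

The next case to consider is that of fibrations in rational surfaces over a surface. Up to birational equivalence, the generic fibre is then a conic bundle or a del Pezzo surface. For conic bundles the conjecture can fail: Schreieder \cite{Sch1} found a unirational fourfold, fibred in conics over $\PP^3$, with a class of order $2$ in $Z^4$. In larger dimension he also obtained rationally connected examples with classes of higher order \cite{Sch2}. For del Pezzo surfaces of degree at least $5$, Cao \cite{Cao} proved that the third unramified cohomology comes from the ground field, apart from a special case in degree $8$. As far as we know, the question was open for del Pezzo fibrations of degree at most $4$. This includes cubic surface bundles, whose unramified classes of degree $2$ are studied in \cite{ABP,P}.

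In this note we answer this question. As an example, let $a$ be a root of $3a^2-3a+1$, and let $\lambda,\theta\in\C$ be algebraically independent over $\Q$. The equation
$$
su^3=y-3a^2x-a^3+c\,(y^2-xy-x^3),\qquad c=\lambda+\theta\Big(s+\frac1s+t+\frac1t\Big),
$$
defines a smooth cubic surface over $\C(s,t)$. We show that $Z^4(X)$ has an element of order $3$ for any smooth projective model $X$ of the corresponding fourfold.

More generally, we obtain the optimal bound in each degree. Put $e_d=1$ for $d\geq 5$, and $e_d=\mathrm{lcm}(1,\ldots,6-d)$ for $1\leq d\leq 4$, so that
$$e_4=2,\qquad e_3=6,\qquad e_2=12,\qquad e_1=60.$$

\begin{thm}\label{main}
\begin{itemize}
\item[(i)] Let $X$ be a smooth projective complex fourfold and let $\pi:X\to S$ be a morphism onto a surface. Assume that the generic fibre is a del Pezzo surface of degree at least $d$, and that $\pi$ has a rational section. Then $e_d\cdot Z^4(X)=0$.
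\item[(ii)] Let $m\in\{2,3,4,5\}$ and $n\geq 1$. There is a smooth projective unirational fourfold $X$, with a morphism $X\to\PP^2$ admitting a rational section, such that the generic fibre is a del Pezzo surface of degree $6-m$ and
$$(\Z/m)^n\subset Z^4(X).$$
\end{itemize}
In particular, $e_d$ is the smallest positive integer for which (i) holds.
\end{thm}

The bound $60$ holds for all fibrations in rational surfaces over a surface with a rational section (see Theorem \ref{bound}). The main part of the theorem is (ii), where one construction gives the four cases.

In section \ref{sstrategy} we explain the strategy and prove two general lemmas. The examples are constructed in section \ref{sex}, and the upper bound is proved in section \ref{sbound}.

\subsubsection*{Notations and reminders.}
All fields are of characteristic zero and contain the algebraic closure $\overline{\Q}$ of $\Q$ in $\C$. We fix a compatible system of roots of unity and we omit Tate twists. Valuations are discrete of rank one.

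\paragraph{Galois cohomology.}
For $a_1,\ldots,a_i\in F^*$, we write $(a_1,\ldots,a_i)\in H^i(F,\Z/m)$ for the cup product of the Kummer classes. Since $-1$ is an $m$-th power in $F$, one has
\begin{equation}\label{steinberg}
(z,z)=0\quad (z\neq 0),\qquad (1-z,z)=0\quad(z\neq 0,1).
\end{equation}
The map $H^3(F,\Z/m)\to H^3(F,\Q/\Z)$ is injective, as a consequence of the Merkurjev--Suslin theorem \cite{MS}.

\paragraph{Residues.}
A valuation $v$ on $F$ with residue field $\kappa(v)$ gives a residue map $\partial_v:H^i(F,\Z/m)\to H^{i-1}(\kappa(v),\Z/m)$. It factors through the cohomology of the completion $F_v$. If $a_2,\ldots,a_i$ are units, then
$$\partial_v(a_1,\ldots,a_i)=\pm v(a_1)\cdot(\bar a_2,\ldots,\bar a_i).$$
For $a,b\in F_v^*$ we write $a\sim b$ if $v(a/b-1)>0$. In this case $a/b$ is an $m$-th power in $F_v$, by Hensel's lemma.

\paragraph{Unramified cohomology.}
For a function field $F/k$, the group $H^i_{nr}(F/k,\Z/m)$ consists of the classes whose residues vanish at all valuations trivial on $k$. One defines $H^i_{nr}(F/k,\Q/\Z)$ in the same way. If $F$ is the function field of a smooth projective $k$-variety, it is enough to consider the codimension one points of this variety \cite[Theorem 4.1.1]{CT}.

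By \cite[Th\'eor\`eme 1.1]{CTV}, if $X$ is a smooth projective complex variety such that $CH_0(X)$ is supported on a surface, then there is an isomorphism of finite groups
\begin{equation}\label{ctv}
H^3_{nr}(\C(X)/\C,\Q/\Z)\simeq Z^4(X).
\end{equation}

\section{The strategy for del Pezzo fibrations}\label{sstrategy}

\subsection{Fibrations in rational surfaces}

Let $K$ be the function field of a smooth projective complex surface $S$, and let $V$ be a smooth projective geometrically rational surface over $K$. By resolution of singularities, $V$ is the generic fibre of a morphism $\pi:X\to S$, where $X$ is a smooth projective fourfold. We call $X$ a {\it model} of $V$. The rational sections of $\pi$ correspond to the $K$-points of $V$. Since the general fibre of $\pi$ is rational, the group $CH_0(X)$ is supported on any multisection, so that (\ref{ctv}) applies.

\subsection{Strategy}

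Let $K=\C(s,t)$. To construct unramified classes on $X$, we show that they vanish over the completions at all valuations which are nontrivial on $K$. This approach goes back to Colliot-Th\'el\`ene and Ojanguren \cite{CTO}; see \cite{Sch1,Sch2} for later forms of it, and \cite{P} for cubic surface bundles. In these works the classes come from the base. Here $H^3(K,\Z/m)=0$, and we proceed as follows.

\begin{enumerate}
\item We define a del Pezzo surface $V$, depending on $s$ and on a parameter $c\in K$, and a Brauer class $\alpha$ on $V$ of the form $(s,\ast)$. The key property is that $\alpha$ vanishes over the completion at any valuation where $c$ has a pole.
\item We choose $c$ with a pole at every valuation of $K$ where the symbol $(s,t)$ is nonzero over the completion. The class $\alpha\cup(t)$ is then unramified over $\C$.
\item We specialize $c$ to a constant. The fourfold becomes rational, and taking residues shows that $\alpha\cup(t)$ has order $m$.
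\end{enumerate}

The last two steps adapt an idea used by Schreieder for quadric bundles \cite[Section 6]{Sch1}. The specialization argument is due to Gabber \cite[Appendix]{CTG}.

\subsection{Two lemmas}

Fix integers $m\geq 2$ and $n\geq 1$, and put
\begin{equation}\label{defg}
g=s+\frac1s+t+\sum_{j=0}^{n-1}\frac1{t-j}\ \in K=\C(s,t).
\end{equation}

\begin{lemma}\label{base}
Let $w$ be a nontrivial valuation on $K$, trivial on $\C$. If $w(g)\geq 0$, then $(s,t-j)=0$ in $H^2(K_w,\Z/m)$ for $0\leq j<n$.
\end{lemma}

\begin{proof}
Put $p=s+1/s$ and $q=g-p$. If $s$ is not a unit, then $w(p)<0$ and $p\sim s^{\pm1}$. If $w(t)<0$, then $q\sim t\sim t-j$ for all $j$. If $w(t-i)>0$ for some $0\leq i<n$, then $q\sim(t-i)^{-1}$, and $t-j\sim i-j$ for $j\neq i$. Hence $w(p)<0$ if and only if $s$ is not a unit, and then $s$ is a power of $p$ modulo $K_w^{*m}$. Similarly, $w(q)<0$ if and only if one of the $t-i$ is not a unit, and then every $t-j$ is a power of $q$ modulo $K_w^{*m}$.

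Since $w(p+q)\geq0$, there are two cases.
\begin{enumerate}
\item Both $w(p)$ and $w(q)$ are nonnegative. Then $s$ and $t-j$ are units, and $(s,t-j)$ comes from the cohomology of the valuation ring of $K_w$, which is $H^2(\kappa(w),\Z/m)$. This group is zero, since $\kappa(w)$ has transcendence degree at most $1$ over $\C$.
\item Both are negative, and $p\sim -q$. Then $(s,t-j)$ is a multiple of $(p,p)=0$.\qedhere
\end{enumerate}
\end{proof}

\begin{lemma}\label{spec}
Let $k_0\subset\C$ be an algebraically closed subfield and let $\theta\in\C$ be transcendental over $k_0$. Let $\mathcal U$ be a flat scheme of finite type over $k_0[\theta]$, with geometrically integral generic fibre $U$, and with integral fibre $U_0$ at $\theta=0$. Let $\gamma$ be a linear combination of symbols of length $i$, whose entries are units at the generic point of $U_0$. If $\gamma$ vanishes in $H^i(\C(U),\Z/m)$, then its reduction $\gamma_0$ vanishes in $H^i(k_0(U_0),\Z/m)$.
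\end{lemma}

\begin{proof}
Let $k_1$ be the algebraic closure of $k_0(\theta)$ in $\C$. The class $\gamma$ vanishes over $k_1(U\times B)$ for some integral $k_1$-variety $B$. Specializing at a smooth $k_1$-point of $B$, we see that it vanishes over $k_1(U)$, and hence over $k'(U)$ for some finite extension $k'$ of $k_0(\theta)$.

Let $R\subset k'$ be the valuation ring of a place above $\theta=0$, and let $\varpi$ be a uniformizer. The residue field of $R$ is $k_0$. The local ring of $\mathcal U_R$ at the generic point of $U_0$ is a discrete valuation ring of $k'(U)$, with uniformizer $\varpi$. The residue of $(\varpi)\cup\gamma=0$ is $\pm\gamma_0$.
\end{proof}

\section{Cyclic covers and examples}\label{sex}

In this section $m\in\{2,3,4,5\}$. Our surfaces are twisted cyclic covers of degree $m$, branched along a curve of genus one. Brauer classes on such covers arise from torsion line bundles on the branch curve (see \cite{AM,IOOV}). We use pencils of branch curves for which these classes have a simple expression.

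\subsection{Pencils of curves of genus one}

\begin{defi}\label{HN}
We define two polynomials $H,N\in\overline\Q[x,y]$. For $m=2$, put
$$H=x,\qquad N=(x-1)(xy^2-1).$$
For $m=3,4,5$, put $N=y^2-xy-x^3$. The nodal cubic $N=0$ is parametrized by
\begin{equation}\label{param}
x=r^2-r,\qquad y=r^3-r^2,\qquad r=y/x.
\end{equation}
We give $x$ and $y$ the weights $2$ and $3$. Under (\ref{param}), the monomials $1,x,y,x^2,xy$ become monic polynomials in $r$ of degrees $0,2,3,4,5$. Those of weight at most $m$ give a basis of the space of polynomials of degree at most $m$ taking the same value at $r=0$ and $r=1$. Let $\zeta$ be a primitive $m$-th root of unity and let $a=1/(1-\zeta)$, so that $1-a=-\zeta a$. Then $(r-a)^m$ lies in this space. We let $H$ be the linear combination of these monomials such that
\begin{equation}\label{Hr}
H(r^2-r,r^3-r^2)=(r-a)^m.
\end{equation}
Its term of highest weight is $y$, $x^2$ or $xy$, for $m=3$, $4$ or $5$.
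\end{defi}

In all cases, $H$ is a nonzero $m$-th power in the function field of each component of the curve $N=0$. We need the following stronger form of this property.

\begin{lemma}\label{power}
Let $\Omega\supset\C$ be a field, complete for a valuation $v$ trivial on $\C$. Let $x,y\in\Omega$ be such that $v(N(x,y))>v(H(x,y))$. Then $H(x,y)$ is an $m$-th power in $\Omega$.
\end{lemma}

\begin{proof}
Let $m=2$, and assume that $x$ is not a square. Then $x\not\sim1$, so that $v(x-1)\leq\min(v(x),0)$. Similarly $v(xy^2-1)\leq 0$. Hence $v(N)\leq v(x)=v(H)$, a contradiction.

For $m\geq3$ we have three cases.
\begin{enumerate}
\item Assume that $\rho=\min(v(x)/2,v(y)/3)$ is negative. Then $v(N)>v(H)\geq m\rho>6\rho$, and $v(xy)\geq5\rho>6\rho$. Hence $v(y^2-x^3)>6\rho$, so that $y^2\sim x^3$. The element $r=y/x$ has valuation $\rho$, and $x\sim r^2$, $y\sim r^3$. Therefore $H\sim r^m$.
\item Assume that $v(x)>0$ and $v(y)\geq0$. Since $v(N)>v(H)\geq0$, we get $v(y)>0$. Then $H\sim H(0,0)=(-a)^m$.
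\item Assume that $v(x)=0$ and $v(y)\geq0$. Then $r=y/x$ is integral, and
$$x=r^2-r-N/x^2,\qquad y=r^3-r^2-rN/x^2.$$
By (\ref{Hr}), we have $v(H-(r-a)^m)\geq v(N)>v(H)$. Hence $H\sim(r-a)^m$.\qedhere
\end{enumerate}
\end{proof}

Let $E_c$ be the affine curve $H+cN=0$.

\begin{lemma}\label{curve}
Let $k$ be an algebraically closed field and let $c\in k$ be transcendental over $\Q$. Then $E_c$ is a smooth integral curve of genus one, and the class of $H$ in $k(E_c)^*/k(E_c)^{*m}$ has order $m$.
\end{lemma}

\begin{proof}
For $m=2$ the equation of $E_c$ is
$$cx(x-1)y^2=(c-1)x-c.$$
The points $0,1,\infty,c/(c-1)$ are distinct. Hence the closure of $E_c$ in $\PP^1\times\PP^1$ is a smooth curve of bidegree $(2,2)$, which is a double cover of the $x$-line branched at these four points. In particular, $x$ is not a square in $k(E_c)$.

Let $m\geq3$. The only base point of the pencil in the affine plane is the point $r=a$ of the curve $N=0$. It is a smooth point of this curve, since $a\neq0,1$. By Bertini's theorem, $E_c$ is smooth. It is given by a Weierstrass equation. Thus the ring $k[E_c]$ is integrally closed, and it has a basis $x^i$, $x^iy$ ($i\geq0$), with poles of order $2i$, $2i+3$ at the point at infinity.

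It remains to show that $H$ is not of the form $h^\ell$, for a prime $\ell$ dividing $m$. Such a function $h$ would lie in $k[E_c]$ and have a pole of order $m/\ell$. No element of $k[E_c]$ has a simple pole, so $m=4$ and $h$ is a linear polynomial in $x$. Both sides of $H=h^2$ are combinations of $1,x,y,x^2$, so this is an identity of polynomials. By (\ref{Hr}), the polynomial $(r-a)^2$ then takes the same value at $0$ and $1$. This gives $\zeta^2=1$, a contradiction.
\end{proof}

\subsection{The surfaces and their Brauer classes}

Let $K$ be a field containing $\C$, let $s\in K^*$, and let $c\in K$ be transcendental over $\Q$. Consider the affine surface
\begin{equation}\label{surface}
su^m=H(x,y)+cN(x,y).
\end{equation}
It is smooth, by Lemma \ref{curve}. We compactify it to a del Pezzo surface $V$ of degree $6-m$ over $K$ as follows. For $m\geq3$, the affine surface is the chart $z=1$.
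\begin{itemize}
\item For $m=2$, the surface $V$ is a double cover of $\PP^1\times\PP^1$, branched along the smooth closure of $E_c$.
\item For $m=3$, it is the cubic surface in $\PP^3_{[z:u:x:y]}$ defined by (\ref{surface}). It is a cyclic cover of the plane, branched along a smooth cubic.
\item For $m=4$, we homogenize (\ref{surface}) to a quartic in $\PP(1,1,1,2)_{[z:u:x:y]}$. Completing the square in $y$, we get a double cover of the plane, branched along a curve $su^4=f(x,z)$. Here $f$ is a binary quartic with distinct roots, since $E_c$ is smooth. Hence the branch curve is smooth.
\item For $m=5$, we homogenize (\ref{surface}) to a sextic in $\PP(1,1,2,3)_{[z:u:x:y]}$. It avoids the two singular points of the ambient space. The section $z=0$ is the curve $y^2=x^3$, which is smooth away from the point $x=y=0$. At this point $V$ is smooth, because of the term $su^5z$.
\end{itemize}

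\begin{lemma}\label{unirat}
The surface $V$ has a $K$-point, and it is unirational over $K'=K(\sigma)$, where $\sigma^m=s$.
\end{lemma}

\begin{proof}
The point $(x,y,u)=(c/(c-1),0,0)$ for $m=2$, and the point $(a^2-a,a^3-a^2,0)$ for $m\geq 3$, lie on $V$. We use that each of the following surfaces is unirational over its ground field:
\begin{itemize}
\item a conic bundle over $\PP^1$ with a rational point and at most seven singular geometric fibres \cite{KM};
\item a smooth cubic surface with a rational point \cite{Ko};
\item a del Pezzo surface of degree $2$ with a rational point which is neither on an exceptional curve nor on the ramification curve \cite{STV}.
\end{itemize}
The first two statements give the cases $m=2$ and $m=3$. For $m=4,5$, let $C\subset V_{K'}$ be the closure of the curve given by (\ref{param}) and $u=(r-a)/\sigma$.

If $m=4$, the anticanonical map $[z:u:x]$ sends $C$ isomorphically onto a smooth conic. By adjunction $C^2=0$, and $|C|$ defines a conic bundle with six singular fibres. If $m=5$, the curve $C$ avoids the base point of the anticanonical pencil $[z:u]$, which sends it isomorphically onto $\PP^1$. Hence $C$ is an exceptional curve, and its contraction is a surface of the third type.
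\end{proof}

\begin{prop}\label{brauer}
Let $\alpha=(s,cN)\in H^2(K(V),\Z/m)$. Then:
\begin{itemize}
\item[(i)] $\alpha\in H^2_{nr}(K(V)/K,\Z/m)$;
\item[(ii)] if $v$ is a valuation on $K(V)$, trivial on $\C$ and such that $v(c)<0$, then $\alpha$ vanishes over the completion $K(V)_v$.
\end{itemize}
\end{prop}

\begin{proof}
(i) Let $D\subset V$ be a prime divisor. The residue of $\alpha$ along $D$ is the class of $s^{\pm v_D(N)}$.

Assume that $D$ meets the affine surface (\ref{surface}), and that $N$ vanishes on $D$. This surface is finite over the $(x,y)$-plane, so $D$ dominates a component of the curve $N=0$. Hence $su^m=H$ is a nonzero $m$-th power in $K(D)$. So is $s$, and the residue is zero.

Assume now that $D$ is at infinity. On $V$ we have $cN=su^m-H$. For $m\geq3$, this function equals $\Phi/z^m$, where $\Phi$ is a weighted homogeneous form of degree $m$. The divisor $z=0$ and the restriction of $\Phi$ to it are as follows:
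$$
\begin{array}{c|ccc}
m&3&4&5\\ \hline
\{z=0\}&su^3=-cx^3&su^4=cy^2&y^2=x^3\\
\Phi|_{z=0}&su^3&su^4&su^5-xy
\end{array}
$$
In each case $\Phi$ does not vanish identically on any component, so that $m$ divides $v_D(N)$. For $m=2$, write $x=x_1/x_0$ and $y=y_1/y_0$. Then $cN=\Phi/(x_0y_0)^2$, where $\Phi=su^2-x_0x_1y_0^2$ and $u$ has bidegree $(1,1)$. The form $\Phi$ restricts to $su^2$ on $D$, which is not the ramification curve. Hence $v_D(N)$ is even.

(ii) By (\ref{surface}), we have $\alpha=(H+cN,cN)$. If $v(cN)<v(H)$, then $H+cN\sim cN$, and over the completion $\alpha=(cN,cN)=0$. Otherwise $v(N)>v(cN)\geq v(H)$, and $H$ is an $m$-th power in $K(V)_v$ by Lemma \ref{power}. By (\ref{steinberg}), we then have
$$\alpha=(1+cN/H,\,-cN/H)=0.\qedhere$$
\end{proof}

\subsection{The fourfolds}

\begin{thm}\label{examples}
Let $m\in\{2,3,4,5\}$ and $n\geq1$. Let $\lambda,\theta\in\C$ be algebraically independent over $\Q$. Let $K=\C(s,t)$ and $c=\lambda+\theta g$, with $g$ as in (\ref{defg}). Let $X\to\PP^2$ be a model of the del Pezzo surface $V$ defined by (\ref{surface}). Then $X$ is unirational, and the classes
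$$\gamma_j=(s,\,cN,\,t-j),\qquad 0\leq j<n,$$
generate a subgroup of $H^3_{nr}(\C(X)/\C,\Z/m)$ isomorphic to $(\Z/m)^n$.
\end{thm}

\begin{proof}
The field $K'=\C(\sigma,t)$ is purely transcendental over $\C$, so $X$ is unirational by Lemma \ref{unirat}.

We check that $\gamma_j=\alpha\cup(t-j)$ is unramified. Let $v$ be a valuation on $\C(X)=K(V)$, trivial on $\C$. We have three cases.
\begin{enumerate}
\item Assume that $v$ is trivial on $K$. Then $t-j$ is a unit, and $\partial_v(\alpha)=0$ by Proposition \ref{brauer}(i). Hence $\partial_v(\gamma_j)=0$.
\item Assume that the restriction $w$ of $v$ to $K$ is nontrivial, and that $w(g)\geq0$. By Lemma \ref{base}, the symbol $(s,t-j)$ vanishes over $K_w\subset\C(X)_v$. Hence $\gamma_j$ vanishes over $\C(X)_v$.
\item Assume that $v(g)<0$. Then $v(c)<0$. By Proposition \ref{brauer}(ii), the class $\alpha$ vanishes over $\C(X)_v$, and so does $\gamma_j$.
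\end{enumerate}

Assume now that $\sum_j b_j\gamma_j=0$, with $b_j\in\Z$. Let $k_0$ be the algebraic closure of $\Q(\lambda)$ in $\C$. Equation (\ref{surface}) defines a flat scheme $\mathcal U$ over $k_0[\theta]$, in the affine space with coordinates $s,t,x,y,u$, where we invert $s$ and all $t-j$. The fibre $U_0$ at $\theta=0$ is given by
$$su^m=F(x,y),\qquad F=H+\lambda N.$$
It is integral, with function field $k_0(x,y,u,t)$. The functions $s$, $cN$ and $t-j$ are units at its generic point. By Lemma \ref{spec},
$$\sum_j b_j\,(F,N,t-j)=0\quad\mbox{ in }H^3(k_0(x,y,u,t),\Z/m).$$
We take the residue along $t=j$, and then along $F=0$. We find that $N^{b_j}$ is an $m$-th power in $k_0(E_\lambda)(u)$, and hence in $k_0(E_\lambda)$. On $E_\lambda$ we have $N=-H/\lambda$. By Lemma \ref{curve}, the integer $m$ divides $b_j$ for every $j$.
\end{proof}

Theorem \ref{main}(ii) follows from Theorem \ref{examples}, Lemma \ref{unirat}, the isomorphism (\ref{ctv}), and the injectivity of $H^3(\C(X),\Z/m)\to H^3(\C(X),\Q/\Z)$.

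\section{Picard lattices and the general bound}\label{sbound}

In this section $K$ is a field of cohomological dimension at most $2$, with absolute Galois group $G$, and $V$ is a smooth projective geometrically rational surface over $K$. We write $\bar V=V\times_K\bar K$ and $M=\Pic\,\bar V$, and we denote by $\omega\in M$ the canonical class.

\subsection{Reduction to the Picard lattice}

The relation between unramified cohomology in degree $3$ and the Galois cohomology of $M$ is known (see \cite{Ka,Cao}). We give a direct proof of the statement that we need.

\begin{prop}\label{perm}
Assume that $V(K)\neq\emptyset$. Let $e$ be an integer such that multiplication by $e$ on $M$ factors through a permutation $G$-lattice. Then $e$ kills $H^3_{nr}(K(V)/K,\Q/\Z)$.
\end{prop}

\begin{proof}
The Bloch--Ogus spectral sequence \cite{BO} gives an exact sequence
$$H^3_{\acute et}(V,\Q/\Z)\to H^3_{nr}(K(V)/K,\Q/\Z)\to CH_0(V)\otimes\Q/\Z\to H^4_{\acute et}(V,\Q/\Z),$$
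where the last map is the cycle map. Since $CH_0(\bar V)=\Z$, the classes of degree zero in $CH_0(V)$ are torsion. As $V$ has a $K$-point, the degree identifies $CH_0(V)\otimes\Q/\Z$ with $H^4_{\acute et}(\bar V,\Q/\Z)=\Q/\Z$. Hence the last map is injective, and the first map is surjective.

The odd cohomology of $\bar V$ vanishes, and $H^2_{\acute et}(\bar V,\Q/\Z)=M\otimes\Q/\Z$. Since $cd(K)\leq2$, the Hochschild--Serre spectral sequence gives
$$H^3_{\acute et}(V,\Q/\Z)\simeq H^1(K,M\otimes\Q/\Z).$$
It is therefore enough to prove the following claim: for any finite extension $K'/K$, with Galois group $G'\subset G$, and any $G$-map $\Z[G/G']\to M$, the image of $H^1(K,\Z[G/G']\otimes\Q/\Z)$ in $H^3(K(V),\Q/\Z)$ is zero.

Such a map is given by an element of $M^{G'}$. Since $V(K')\neq\emptyset$, this element is the class of a line bundle $L$ on $V_{K'}$. By Shapiro's lemma, the group under consideration is $H^1(K',\Q/\Z)$. An element $\chi\in H^1(K',\Z/\nu)$ is sent, up to sign, to the corestriction of
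$$\chi\cup c_1(L)\in H^3_{\acute et}(V_{K'},\Z/\nu).$$
This class vanishes at the generic point, because $c_1(L)$ does.
\end{proof}

\subsection{Lines and conics}

\begin{lemma}\label{lattice}
The hypothesis on $e$ in Proposition \ref{perm} holds in the following cases:
\begin{itemize}
\item[(i)] $V$ is a del Pezzo surface of degree $d\leq4$, and $e=e_d$;
\item[(ii)] $V$ is a conic bundle over a conic, and $e=2$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Sigma\subset M$ be a finite $G$-stable set. The endomorphism
$$\varphi(\xi)=\sum_{\ell\in\Sigma}(\xi\cdot\ell)\,\ell$$
of $M$ factors through the permutation lattice $\Z[\Sigma]$. Suppose that $\varphi=-e$ on the orthogonal complement $M_0^\perp$ of a sublattice $M_0\subset M^G$. Then $\varphi+e$ factors through $M/M_0^\perp\subset\mathrm{Hom}(M_0,\Z)$, which is a lattice with trivial action. Hence $e=(\varphi+e)-\varphi$ factors through a permutation lattice. It remains to choose $\Sigma$ and $M_0$.

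(i) Let $M_0=\Z\omega$. The Weyl group $W$ of $V$, of type $D_5$, $E_6$, $E_7$ or $E_8$, fixes $\omega$ and acts absolutely irreducibly on $\omega^\perp\otimes\Q$, which has dimension $9-d$ (see \cite[Chapter IV]{M}). Let $\Sigma$ be the set of classes of conics if $d=4$, and the set of classes of exceptional curves if $d\leq3$. This set is stable under $G$ and under $W$. Hence $\varphi$ preserves $\omega^\perp$ and acts on it by a scalar.

The trace of $\varphi$ on $\omega^\perp$ is $\sum_{\ell}\ell_0^2$, where $\ell_0$ is the orthogonal projection of $\ell$ to $\omega^\perp\otimes\Q$. We have $\ell_0^2=\ell^2-(\ell\cdot\omega)^2/d$. This gives the following values:
$$
\begin{array}{c|cccc}
d&4&3&2&1\\ \hline
|\Sigma|&10&27&56&240\\
\ell_0^2&-1&-4/3&-3/2&-2\\
|\Sigma|\,\ell_0^2/(9-d)&-2&-6&-12&-60
\end{array}
$$
Thus $\varphi=-e_d$ on $\omega^\perp$.

(ii) Let $M_0$ be generated by $\omega$ and by the class of a geometric fibre. Let $\Sigma$ consist of the components $\ell_i,\ell_i'$ of the singular geometric fibres. The classes $\ell_i-\ell_i'$ span $M_0^\perp\otimes\Q$. Since $\ell_i^2=(\ell_i')^2=-1$ and $\ell_i\cdot\ell_i'=1$, we have $\varphi(\ell_i-\ell_i')=-2(\ell_i-\ell_i')$.
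\end{proof}

\subsection{A general bound for fibrations in rational surfaces}

\begin{thm}\label{bound}
Let $X$ be a smooth projective complex fourfold and let $\pi:X\to S$ be a morphism onto a surface, whose generic fibre $V$ is a geometrically rational surface. Let $I$ be the greatest common divisor of the degrees of the closed points of $V$. Then $Z^4(X)$ is killed by $60I$. It is killed by $e_dI$ if $V$ is a del Pezzo surface of degree $d$, and by $2I$ if $V$ is a conic bundle.
\end{thm}

\begin{proof}
The field $K=\C(S)$ has cohomological dimension $2$. By (\ref{ctv}), the group $Z^4(X)$ embeds in $A=H^3_{nr}(K(V)/K,\Q/\Z)$. We prove the bounds for $A$.

Assume first that $V(K)\neq\emptyset$. If $V$ is a del Pezzo surface of degree at least $5$, then it is $K$-rational \cite[Theorem 29.4]{M}, and $A=H^3(K,\Q/\Z)=0$. For the other del Pezzo surfaces, and for conic bundles, we apply Proposition \ref{perm} and Lemma \ref{lattice}. An arbitrary $V$ is $K$-birational to a del Pezzo surface or to a conic bundle \cite{I}. Both $A$ and the existence of a $K$-point are birational invariants, so $60A=0$.

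In general, let $e$ be the relevant integer $60$, $e_d$ or $2$, and let $K'$ be the residue field of a closed point of $V$. We apply the first case over $K'$ and take the corestriction. This shows that $[K':K]\,e$ kills $A$. Hence so does $Ie$.
\end{proof}

If $\pi$ has a rational section, then $I=1$. Since $e_{d'}$ divides $e_d$ for $d'\geq d$, we obtain Theorem \ref{main}(i). By Theorem \ref{main}(ii), an integer for which (i) holds is divisible by every $m$ with $2\leq m\leq 6-d$, and hence by $e_d$. This finishes the proof of Theorem \ref{main}.

\begin{rema}
For $d\leq3$, different prime powers dividing $e_d$ are realized here on different fourfolds. We do not know whether a single fibration of degree $d$ can have an element of order $e_d$ in $Z^4$. We also do not know the optimal bounds for fibrations without a rational section.
\end{rema}

\end{document}
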